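\documentclass[12pt,oneside]{amsproc}
\usepackage{a4wide,amsmath,amssymb,amsthm,tikz,hyperref}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Co}{\mathbb C}
\newcommand{\Qo}{\mathbb Q}
\newcommand{\Zo}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{que}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{con}[lem]{Construction}
\newtheorem{rem}[lem]{Remark}

\begin{document}
\title[Cell decompositions of Hilbert schemes]{Equivariant obstructions to cell decompositions of Hilbert schemes of points}
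\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hilbert scheme of $d$ points in affine or projective space of dimension at least three has odd cohomology, and hence no affine paving, for all large $d$. Moreover, every irreducible Galois representation coming from a smooth projective variety over $\Qo$ occurs in its cohomology, up to a Tate twist, once $d$ is large. The proof combines torus localization, von Staudt's constructions, and an identity which removes crossings from drawings of point--line configurations.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the question below. Its terms are made precise in the next few paragraphs.

\begin{que}\label{queMain}
In which dimensions can Hilbert schemes of points be paved by affine cells?
\end{que}

Let $\Hilb^d(Z)$ be the Hilbert scheme of length $d$ subschemes of a variety $Z$, and let $\Hilb^d_0(\A^n)$ be the projective variety of those subschemes of $\A^n$ which are supported at the origin. Throughout the paper, $X_{n,d}$ stands for any one of
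\[
\Hilb_0^d(\A^n),\qquad \Hilb^d(\A^n),\qquad \Hilb^d(\Pj^n).
\]
These schemes are defined over $\Qo$. The torus $T=\Gm^n$ acts on each of them with finitely many fixed points. The fixed points are given by monomial ideals, so they are rational.

\begin{defin}
An \emph{affine paving} of a complex variety is a finite filtration by closed subvarieties whose successive differences are disjoint unions of affine spaces.
\end{defin}

A paved variety has no compactly supported cohomology in odd degrees. For $n=1$ the three varieties are a point, $\A^d$ and $\Pj^d$. For $n=2$ they are paved by a theorem of Ellingsrud and Str{\o}mme~\cite{ES}: the flow of a suitable one-parameter subgroup of $T$ provides one cell for each fixed point. This theorem underlies G\"ottsche's formula and the description of the cohomology of Hilbert schemes of all surfaces~\cite{GS}.

For $n\geqslant3$ the flow and its fixed points are still there, but the Hilbert scheme is singular, and the attracting sets have no reason to be cells. This does not exclude some other paving, or at least the vanishing of odd cohomology. We rule out both.

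\begin{thm}\label{thmPaving}
The varieties $X_{n,d}$ have affine pavings for all $d$ if and only if $n\leqslant 2$. For $n\geqslant 3$, the dimension of $H_c^{\mathrm{odd}}(X_{n,d}(\Co);\Qo)$ tends to infinity with $d$.
\end{thm}

The inclusion of $\Hilb^d_0(\A^n)$ in $\Hilb^d(\A^n)$ is a homotopy equivalence on complex points~\cite{Totaro}, so the second statement holds for ordinary cohomology as well.

The obstruction is arithmetic. Fix a prime $\ell$. For a variety $X$ over $\Qo$, write $H_c^i(X)$ for the \'etale cohomology $H^i_c(X_{\overline\Qo};\Qo_\ell)$. It is a representation of $\Gal(\overline\Qo/\Qo)$, and its Jordan--H\"older factors will be called simply \emph{factors}. The \emph{twists} of a representation $\rho$ are the representations $\rho(a)=\rho\otimes\Qo_\ell(a)$, $a\in\Zo$.

\begin{defin}
An irreducible representation $\rho$ \emph{comes from geometry} if it is a factor of $H_c^i(Y)$ for a smooth projective variety $Y$ over $\Qo$. It is \emph{Tate} if it is a twist of the trivial representation.
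\end{defin}

For instance, the character of a quadratic field $K$ comes from $Y=\Spec K$ and is not Tate.

\begin{thm}\label{thmUniversal}
For every $\rho$ coming from geometry there is a number $d_0$ such that a twist of $\rho$ is a factor of $H_c^*(X_{n,d})$ for all $n\geqslant3$ and $d\geqslant d_0$. If $\rho$ is not Tate, its twists occur in both odd and even degrees.
\end{thm}

The strategy is taken from Ayzenberg and Sorokin~\cite{AS}. They prove that certain manifolds of sparse isospectral matrices carry no diagonalizing flow, because the total Betti number exceeds the number of torus fixed points. They never compute the cohomology of the whole manifold. Instead they use the fact that vanishing of odd cohomology passes to fixed sets of subtori, and find a fixed set, labelled by a forbidden graph, where it fails. For Hilbert schemes this plan takes the following form.
\begin{enumerate}
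\item Localization. Every factor of the cohomology of the fixed set of a subtorus occurs, up to twist, in the cohomology of the ambient variety.
\item A bipartite graph $\Gamma$ defines a variety $M_\Gamma$ of configurations of points and lines in $\Pj^2$. If $\Gamma$ is an intersection graph of connected sets in the plane, then $M_\Gamma$ is open and closed in the fixed set of a two-dimensional subtorus acting on $X_{3,d}$.
\item By von Staudt's constructions, the point counts of all the $M_\Gamma$ over finite fields generate the point counts of all varieties.
\item The graphs produced in item 3 need not satisfy the planarity condition of item 2. We prove an identity which replaces an unwanted crossing by a linear combination of planar pictures. This is the main new step, and it is what makes dimension three accessible.
\end{enumerate}

Earlier results on Question~\ref{queMain} point in both directions. The motives of Hilbert schemes of at most eight points in $\A^n$ are polynomials in the class of the line~\cite{GMMR}, and $\Hilb^d(\A^\infty)$ has the cohomology of a Grassmannian~\cite{HJNTY}. On the other hand, Erman~\cite{Erman} proved Murphy's law for the singularities of Hilbert function strata, Jelisiejew~\cite{Jel} proved it up to retraction for Hilbert schemes of points in $\A^{16}$, and Farkas, Pandharipande and Sammartano~\cite{FPS} found irrational components for $n\geqslant12$. See~\cite{JelOpen} for a survey of the open problems in this area.

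The closest work known to us is that of Schmiermann~\cite{Sch}. He identifies the torus-fixed components of Quot schemes of $\A^n$ with incidence schemes, describes the graphs that occur, and deduces Murphy's law for these fixed loci when $n\geqslant4$ and the rank is at least $3$. Item 2 adapts that description to Hilbert schemes. The idea of proving universality for the linear span of a family of point counts is due to Belkale and Brosnan~\cite{BB}. To our knowledge, neither theorem above was known for $n=3$.

Section~\ref{secOutline} deduces the two theorems from three lemmas. The lemma on fixed sets is proved in Section~\ref{secHoney}, and the two counting lemmas in Section~\ref{secRing}. In Section~\ref{secLast} we treat nested Hilbert schemes of the plane and Hilbert schemes of arbitrary smooth varieties.

\section{Notation, main lemmas, and the course of the proof}\label{secOutline}

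A variety is a separated scheme of finite type, possibly reducible. Nilpotents do not affect cohomology and are ignored. We use three standard facts, for which see~\cite[Ch.~4]{Serre}.
\begin{enumerate}
\item[(E1)] There is a natural isomorphism $H^i_c(X)\cong H^i_c(X(\Co);\Qo)\otimes\Qo_\ell$.
\item[(E2)] Let $X$ be separated of finite type over $\Zo$. For all but finitely many primes $p$, the representations $H^i_c(X_\Qo)$ are unramified at $p$, and $\#X(\mathbb F_p)$ is the alternating sum of the traces of the geometric Frobenius on them.
\item[(E3)] (Deligne) If $Y$ is smooth and projective, then for all but finitely many $p$ the eigenvalues of this Frobenius on $H_c^i(Y)$ have absolute value $p^{i/2}$.
\end{enumerate}

For an irreducible representation $\rho$ and $\eps\in\Zo/2$, let $b^\eps_\rho(X)$ be the number of factors of $\bigoplus_{i\equiv\eps}H^i_c(X)$ which are twists of $\rho$, counted with multiplicity. The next statement is Borel's localization theorem with the Galois action taken into account. It plays the role that \cite[Lem.~2.2]{MP} plays in~\cite{AS}, and it needs neither smoothness nor compactness.

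\begin{lem}\label{lemLocal}
Let a split torus $T'$ act on a variety $X$ over $\Qo$. Then $b_\rho^\eps(X^{T'})\leqslant b^\eps_\rho(X)$. Equality holds if $b_\rho^{\eps+1}(X)=0$.
\end{lem}

\begin{proof}
By induction on the rank we may assume $T'=\Gm$. Put $e=\dim X$ and $r=e+1$, and let $k\in\{2e,2e+1\}$ have parity $\eps$. For an invariant subvariety $U\subseteq X$ put $U_r=(U\times(\A^{r+1}\setminus0))/\Gm$.

The bundle $X_r\to\Pj^r$ is trivial over each standard cell. Hence there is a Galois-equivariant spectral sequence converging to $H^*_c(X_r)$ whose first page in total degree $j$ is
\[
\bigoplus_{a=0}^r H_c^{j-2a}(X)(-a).
\]
For $j=k$, exactly $b^\eps_\rho(X)$ factors of this sum are twists of $\rho$. So $H^k_c(X_r)$ has at most $b^\eps_\rho(X)$ such factors. If $b_\rho^{\eps+1}(X)=0$, there are none in total degrees $k\pm1$, so no differential can remove one and the bound is attained. By the K\"unneth formula, $H^k_c(X^{T'}\times\Pj^r)$ has exactly $b_\rho^\eps(X^{T'})$ such factors.

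It remains to check that the restriction $H^k_c(X_r)\to H^k_c(X^{T'}\times\Pj^r)$ is an isomorphism. By (E1) this can be done on complex points. Let $U=X\setminus X^{T'}$. The map
\[
U_r(\Co)=(U(\Co)\times S^{2r+1})/S^1\longrightarrow U(\Co)/S^1
\]
is proper, and its fibres are lens spaces of dimension $2r+1$. It therefore induces isomorphisms on $H^j_c(\,\cdot\,;\Qo)$ for $j\leqslant 2r$. Its target has dimension less than $2e$. Hence $H^j_c(U_r)=0$ for $2e\leqslant j\leqslant 2e+2$, and the long exact sequence of the pair gives the claim.
\end{proof}

We now describe the fixed sets which will be used. All graphs are finite and bipartite, with vertices divided into \emph{point vertices} and \emph{line vertices}.

\begin{defin}
The \emph{incidence scheme} $M_\Gamma$ parametrizes assignments of a point of $\Pj^2$ to each point vertex of $\Gamma$ and a line in $\Pj^2$ to each line vertex, such that for every edge the point lies on the line. Coincidences and additional incidences are allowed, so $M_\Gamma$ is projective over $\Zo$. We put $N_\Gamma(q)=\#M_\Gamma(\Fq)$.
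\end{defin}

\begin{defin}
A \emph{drawing} is a pair $(P,L)$ of subsets of $\mathbb R^2$, each a finite union of closed segments. Its graph has a point vertex for each connected component of $P$, a line vertex for each component of $L$, and an edge whenever a component of $P$ meets a component of $L$. Graphs of drawings are called (bipartite) \emph{string graphs}.
\end{defin}

The following lemma is proved in Section~\ref{secHoney}.

\begin{lem}\label{lemFixed}
For every nonempty string graph $\Gamma$ there is a number $d_0$ with the following property. For all $n\geqslant 3$ and $d\geqslant d_0$ there is a subtorus $T'\subset T$ such that $M_\Gamma$ is isomorphic over $\Qo$ to an open and closed subvariety of $X_{n,d}^{T'}$.
\end{lem}

The next two lemmas are proved in Section~\ref{secRing}. They concern functions of a prime power $q$.

\begin{lem}\label{lemStaudt}
For every scheme $Y$ of finite type over $\Zo$, the function $\#\PGL_3(\Fq)\cdot\#Y(\Fq)$ is a $\Zo$-linear combination of functions $N_\Gamma$.
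\end{lem}

\begin{lem}\label{lemUncross}
For every graph $\Gamma$ there is $s\geqslant0$ such that $(q^2-q)^sN_\Gamma$ is a $\Zo[q]$-linear combination of functions $N_{\Gamma'}$, where all the $\Gamma'$ are string graphs.
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thmUniversal} and~\ref{thmPaving}]
Let $\rho$ be a factor of $H_c^i(Y)$ with $Y$ smooth and projective, and choose a projective model of $Y$ over $\Zo$. By Lemmas~\ref{lemStaudt} and~\ref{lemUncross}, there are polynomials $f\neq0$ and $f_j$ in $\Zo[q]$ and string graphs $\Gamma_j$ such that
\begin{equation}\label{eqCount}
f(q)\,\#Y(\Fq)=\sum_j f_j(q)N_{\Gamma_j}(q)\qquad\text{for all } q.
\end{equation}
The graphs may be taken nonempty, since adding an isolated vertex multiplies a count by $q^2+q+1$.

Let $R$ be the Grothendieck group of continuous finite-dimensional $\Qo_\ell$-representations of $\Gal(\overline\Qo/\Qo)$, and let a variable $t$ act on $R$ by twisting with $\Qo_\ell(-1)$. The twists of an irreducible representation have distinct determinants. So $R$ is a free $\Zo[t^{\pm1}]$-module, with one basis element for each irreducible representation up to twist. Put $\chi(X)=\sum_k(-1)^k[H^k_c(X)]\in R$. By (E2), Chebotarev's theorem and the linear independence of characters, \eqref{eqCount} implies
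\[
f(t)\chi(Y)=\sum_j f_j(t)\chi(M_{\Gamma_j}).
\]
By (E3), $\rho$ occurs in $H_c^*(Y)$ only in degree $i$, so the $\rho$-coordinate of $\chi(Y)$ is nonzero. It stays nonzero after multiplication by $f(t)$. Hence a twist of $\rho$ is a factor of $H_c^*(M_{\Gamma_j})$ for some $j$.

Take $d_0$ from Lemma~\ref{lemFixed} for this graph, and let $X=X_{n,d}$ with $n\geqslant3$ and $d\geqslant d_0$. Lemma~\ref{lemLocal} gives, for some $\eps$,
\[
b^\eps_\rho(X)\geqslant b_\rho^\eps(X^{T'})\geqslant b_\rho^\eps(M_{\Gamma_j})>0.
\]
Suppose that $b^{\eps+1}_\rho(X)=0$. The equality case of Lemma~\ref{lemLocal}, applied to the full torus, gives $b_\rho^\eps(X^T)>0$. Since $X^T$ is a finite set of rational points, $\rho$ is then Tate. This proves Theorem~\ref{thmUniversal}.

The characters of quadratic fields are not Tate, and no two of them are twists of each other. By Theorem~\ref{thmUniversal}, for $n\geqslant3$ any finite set of them occurs, up to twists, in $H^{\mathrm{odd}}_c(X_{n,d})$ for all large $d$. Together with (E1) and~\cite{ES}, this proves Theorem~\ref{thmPaving}.
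\end{proof}

\begin{rem}
The Euler characteristic of $X=X_{n,d}$ equals $\#X^T$, so its total Betti number is $\#X^T+2\dim H_c^{\mathrm{odd}}(X)$. Thus, for large $d$, no CW complex with one cell for each monomial ideal is homotopy equivalent to $\Hilb^d_0(\A^3)(\Co)$. This is the counterpart of the Morse inequality argument of~\cite{AS}.
\end{rem}

\section{The Honeycomb, the Box, and homogeneous ideals}\label{secHoney}

\subsection{From drawings to convex sets}

Order $\Zo^3$ coordinatewise. A subset $C$ is \emph{convex} if $u\leqslant w\leqslant u'$ and $u,u'\in C$ imply $w\in C$. Let $V$ be a three-dimensional vector space over $\Qo$. For a finite set $C\subset\Zo^3$ and a monotone function $h\colon C\to\{1,2\}$, let $M(C,h)$ be the scheme of families of subspaces $(V_u)_{u\in C}$ of $V$ such that
\[
\dim V_u=h(u),\qquad V_u\subseteq V_{u'}\ \text{ whenever } u\leqslant u'.
\]

\begin{lem}\label{lemHoney}
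For every string graph $\Gamma$ there are a finite convex set $C\subset\Zo^3$ and a monotone function $h\colon C\to\{1,2\}$ such that $M(C,h)\cong M_\Gamma$ over $\Qo$.
\end{lem}

\begin{proof}
Let $\sigma(u)=u_1+u_2+u_3$, and let $\pi$ be the orthogonal projection of $\mathbb R^3$ along $(1,1,1)$. Scale the metric of the target plane so that the standard basis vectors project to unit vectors. Consider the lattice points with $\sigma\in\{-1,0\}$, and join the comparable ones by edges. The map $\pi$ identifies this graph, the \emph{honeycomb}, with the edge graph of a tiling of the plane by regular hexagons of diameter $2$.

Place a drawing $(P,L)$ of $\Gamma$ in this plane. Dilate it so that any two disjoint components, of the same or of different kinds, are at distance greater than $12$. For a component $c$ of $P$, let $K_c\subset\Zo^3$ be the set of honeycomb vertices of all closed hexagons meeting $c$. For a component $c$ of $L$, form the same set and translate it by $(1,1,1)$ to obtain $K_c$; then $\sigma\in\{2,3\}$ on $K_c$. Each $K_c$ is connected under comparability, because $c$ is connected. Put
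\[
C=\Bigl\{w\in\Zo^3 \Bigm| u\leqslant w\leqslant u' \text{ for some } u,u'\in\bigcup\nolimits_c K_c\Bigr\}.
\]
This set is finite and convex, and $-1\leqslant\sigma\leqslant3$ on it. Let $h(w)=1$ if $\sigma(w)\leqslant0$, and $h(w)=2$ otherwise.

If $h(w)=1$, then $w$ lies at most one step above an element of $K_c$ for a component $c$ of $P$. If $h(w)=2$, then $w$ lies at most two steps below an element of $K_c$ for a component $c$ of $L$. In both cases $\pi(w)$ is within distance $4$ of $c$. So $c$ is unique, and we denote it by $c(w)$. Nested subspaces of equal dimension coincide. Therefore, in any family from $M(C,h)$, the subspace $V_w$ depends only on $c(w)$.

If $w\leqslant w'$ in $C$, their projections are within distance $4$. Then $c(w)$ and $c(w')$ are within distance $12$, so they are equal or adjacent in $\Gamma$. Conversely, if a component $c$ of $P$ meets a component $c'$ of $L$, some hexagon meets both. Each vertex $u$ of that hexagon gives a comparable pair $u\in K_c$, $u+(1,1,1)\in K_{c'}$. Hence the remaining conditions in the definition of $M(C,h)$ are exactly the incidences prescribed by $\Gamma$.
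\end{proof}

\subsection{From convex sets to ideals}

A family $(V_u)$ looks like part of a $\Zo^3$-graded submodule of a free module of rank three. We choose a coarser grading for which the polynomial ring itself looks like such a free module over a large box.

\begin{con}
Translate $C$ into the box $\{0,\ldots,m-1\}^3$, for some $m\geqslant1$. Grade $S=\Qo[x,y,z]$ by
\[
\deg x=(m+1,0),\qquad \deg y=(m,0),\qquad \deg z=(0,1).
\]
This grading corresponds to a two-dimensional subtorus $T'\subset\Gm^3$. The kernel of $\deg\colon\Zo^3\to\Zo^2$ is generated by $v=(m,-m-1,0)$. Let $A$ be the monoid of degrees of monomials, with $\alpha\leqslant\beta$ if $\beta-\alpha\in A$. For $u\in C$ put
\[
\phi(u)=\deg\bigl(u+(0,2m+2,0)\bigr).
\]
The monomials of degree $\phi(u)$ have exponents $(u_1+km,\,u_2+(2-k)(m+1),\,u_3)$. As $u$ lies in the box, these are nonnegative exactly for $k=0,1,2$. Thus
\begin{equation}\label{eqPiece}
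S_{\phi(u)}=x^{u_1}y^{u_2}z^{u_3}\cdot V,\qquad\text{where } V=\langle y^{2m+2},\,x^my^{m+1},\,x^{2m}\rangle .
\end{equation}
\end{con}

\begin{lem}\label{lemBox}
If $u,u'\in C$, $w\in\Zo^3_{\geqslant0}$ and $\phi(u)+\deg w=\phi(u')$, then $u'=u+w$. Consequently $\phi$ is injective, and $\phi(C)$ is convex in $A$.
\end{lem}

\begin{proof}
We have $u'-u-w=kv$ for an integer $k$. The first coordinate gives $km\leqslant u_1'-u_1<m$, and the second gives $-k(m+1)\leqslant u_2'-u_2<m$. Hence $k=0$. Taking $w=0$ shows that $\phi$ is injective.

Suppose $\phi(u)\leqslant\alpha\leqslant\phi(u')$. Write $\alpha=\phi(u)+\deg w$ and $\phi(u')=\alpha+\deg w'$ with $w,w'\geqslant0$. Then $u'=u+w+w'$. So $u+w\in C$ by convexity, and $\alpha=\phi(u+w)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemFixed}]
Take $(C,h)$ from Lemma~\ref{lemHoney}, and let $n=3$ first. For $J\geqslant0$ consider the finite lower set
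\[
D=\{\alpha\in A\mid \alpha\leqslant\phi(u)\text{ for some }u\in C\}\cup\{(0,j)\mid 0\leqslant j\leqslant J\}.
\]
The fixed scheme $\Hilb^d(\A^3)^{T'}$ parametrizes homogeneous ideals, and the dimensions of their graded pieces are locally constant on it (see~\cite{HS}). So we obtain an open and closed subscheme by requiring
\[
I_\alpha=S_\alpha\ \text{ for }\alpha\notin D,\qquad
I_\alpha=0\ \text{ for }\alpha\in D\setminus\phi(C),\qquad
\dim I_{\phi(u)}=h(u)\ \text{ for }u\in C.
\]
Here $d$ is the codimension determined by these conditions. Since $S_{(0,j)}$ is spanned by $z^j$, this codimension takes every sufficiently large value as $J$ varies.

By~\eqref{eqPiece}, a graded subspace $I$ with these dimensions is the same as a family of subspaces $V_u\subset V$ of dimensions $h(u)$. It is an ideal if and only if $S_{\beta-\alpha}I_\alpha\subseteq I_\beta$ for all $\alpha\leqslant\beta$. This inclusion is automatic unless $\beta\in D$ and $I_\alpha\neq0$. In that case $\alpha\in D$, so $\alpha=\phi(u)$ for some $u\in C$. The first coordinate of $\beta$ is then positive, so $\beta$ lies below an element of $\phi(C)$. By Lemma~\ref{lemBox}, $\beta=\phi(u')$ with $u\leqslant u'$, and the only monomial of degree $\beta-\alpha$ has exponent $u'-u$. The inclusion now says that $V_u\subseteq V_{u'}$.

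This argument applies unchanged to families over any $\Qo$-algebra. Hence our subscheme is isomorphic to $M(C,h)\cong M_\Gamma$.

For $n>3$, replace $T'$ by $T'\times\Gm^{n-3}$ and require $I_\alpha$ to be the whole graded piece in every degree involving the new variables. This gives the same subscheme.

The origin is the only point of $\A^n$ fixed by $T'$, so $\Hilb^d_0(\A^n)$ has the same fixed set as $\Hilb^d(\A^n)$. Finally, $M_\Gamma$ is open in $\Hilb^d(\Pj^n)^{T'}$ because $\Hilb^d(\A^n)$ is open in $\Hilb^d(\Pj^n)$, and it is closed because it is projective.
\end{proof}

\section{The Frame, the Ring, and counting points}\label{secRing}

In this section points and lines belong to $\Pj^2(\Fq)$. We write $[\,\cdot\,]$ for the indicator of a condition.

\subsection{Arithmetic in a projective frame}

The following argument is classical. It goes back to von Staudt and underlies Mn\"ev's universality theorem; compare~\cite{BB}. We give it in full because we need an exact count.

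\begin{proof}[Proof of Lemma~\ref{lemStaudt}]
Cutting $Y$ into affine pieces, we may assume that it is given by equations $f_i=g_i$ in variables $t_1,\ldots,t_k$, where $f_i$ and $g_i$ have nonnegative integer coefficients. We build a finite system of unknown points and lines, with conditions of the forms $p\in l$ and $p\notin l$, which has $\#\PGL_3(\Fq)\cdot\#Y(\Fq)$ solutions. Expanding $[p\notin l]=1-[p\in l]$ then proves the lemma.

Start with four points and six lines, one for each pair of points. Each line must contain its two points and miss the other two. The solutions are the projective frames, on which $\PGL_3(\Fq)$ acts simply transitively. We may therefore fix affine coordinates $(\xi,\eta)$ in which the four points are $(0,0)$, $(1,1)$, and the horizontal and vertical directions. The six lines include the line at infinity, the diagonal, and the lines $\xi=0$ and $\xi=1$.

Represent a number $a$ by the point $(a,a)$. For each $t_j$ add a point which lies on the diagonal and not on the line at infinity. Given the points representing $a$, $b$ and $c$, add in turn:
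\begin{itemize}
\item the lines $\eta=a$, $\eta=c$ and $\xi=b$, and the points $(1,a)$ and $(0,c)$;
\item the line through $(0,0)$ and $(1,a)$, and its point at infinity;
\item the line $\eta=a\xi+c$ joining that point to $(0,c)$, and the point $(b,ab+c)$;
\item the line $\eta=ab+c$, and its intersection with the diagonal.
\end{itemize}
Each new element is required to be incident to two earlier elements, and these two are distinct for all values of $a,b,c$. So every new element exists and is unique.

Starting from $0$, $1$ and the $t_j$, the operation $ab+c$ produces all the $f_i$ and $g_i$. Finally, add the vertical line through $(g_i,g_i)$ and require it to contain $(f_i,f_i)$. For a fixed frame, the solutions of the whole system correspond bijectively to $Y(\Fq)$.
\end{proof}

\subsection{Tiles}

In a drawing, a point strand can cross a line strand only at the price of an incidence. We show that a crossing which imposes no condition is a linear combination of legal pictures. Linear combinations of planar gadgets are used in a similar way in counting complexity.

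\begin{con}
A \emph{tile} is a drawing $(P,L)$ in a square such that $P$ meets the boundary exactly at the midpoints of the left and right sides, and $L$ meets it exactly at the midpoints of the bottom and top sides. Its \emph{weight} $w(p,p',l,l')$ is the number of $\Fq$-points of its incidence scheme in which the components at the left, right, bottom and top receive the values $p$, $p'$, $l$ and $l'$ respectively.

We regard a weight as a function of $q$ and of $(p,p',l,l')$. Let $\mathcal W$ be the $\Zo[q]$-module spanned by the weights of all tiles.
\end{con}

\begin{lem}\label{lemRing}
The function $(q^2-q)[p=p'][l=l']$ belongs to $\mathcal W$.
\end{lem}

\begin{proof}
Four disjoint stubs form a tile of weight $1$. Joining the horizontal stubs, the vertical stubs, or both, gives tiles of weights
\[
[p=p'],\qquad [l=l'],\qquad [p=p'][l=l'][p\in l].
\]

Given any tile, shrink it towards the centre and extend its four ends to the boundary by straight legs. This does not change its weight. We may now add to $P$ a segment in the collar from a horizontal leg to a vertical leg. Hence $\mathcal W$ is closed under multiplication by each of $[p\in l]$, $[p\in l']$, $[p'\in l]$, $[p'\in l']$. It is therefore closed under multiplication by
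\[
\gamma=[p\notin l]\,[p\notin l']\,[p'\notin l]\,[p'\notin l'].
\]

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}[scale=0.9]
\draw[gray] (-2,-2) rectangle (2,2);
\draw[gray,fill=gray!20] (-0.5,-0.5) rectangle (0.5,0.5);
\draw[very thick] (-2,0)--(-0.5,0) (0.5,0)--(2,0);
\draw[very thick,dashed] (0,-2)--(0,-0.5) (0,0.5)--(0,2);
\draw[very thick] (-1.2,-1.2)--(1.2,-1.2) (-1.2,1.2)--(1.2,1.2);
\draw[very thick,dashed] (-1.2,-1.2)--(-1.2,1.2) (1.2,-1.2)--(1.2,1.2);
\node[left] at (-2,0) {$p$}; \node[right] at (2,0) {$p'$};
\node[below] at (0,-2) {$l$}; \node[above] at (0,2) {$l'$};
\node[below] at (0.7,-1.2) {$a$}; \node[above] at (0.7,1.2) {$a'$};
\node[left] at (-1.2,0.7) {$k$}; \node[right] at (1.2,0.7) {$k'$};
\end{tikzpicture}
\end{center}
\caption{A ring around a tile. Solid segments belong to $P$, dashed ones to $L$.}\label{figRing}
\end{figure}

Alternatively, we may add a square \emph{ring} in the collar, with its horizontal sides in $P$ and its vertical sides in $L$; see Fig.~\ref{figRing}. This multiplies the weight by the number $\nu=\nu(p,p',l,l')$ of choices of points $a,a'$ and lines $k,k'$ such that
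\[
a\in l,\qquad a'\in l',\qquad a,a',p\in k,\qquad a,a',p'\in k'.
\]
So $\mathcal W$ is also closed under multiplication by $\nu$.

We compute $\nu$ when $\gamma=1$. A point $a\in l$ determines $k=ap$, $k'=ap'$ and $a'=k\cap l'$. The only remaining condition is $a'\in k'$. It holds if $k=k'$. If $k\neq k'$, these lines meet only at $a$, so it holds exactly when $a\in l'$. Therefore
\[
\nu=\#\{a\in l\mid a\in l',\ \text{or } a,p,p'\text{ are collinear}\}.
\]
If $p=p'$ or $l=l'$, then $\nu=q+1$. Otherwise this set consists of the points $l\cap l'$ and $l\cap pp'$, so $\nu$ is $1$ or $2$. In all cases,
\[
\gamma\,(\nu-1)(\nu-2)=(q^2-q)\,\gamma\,\bigl([p=p']+[l=l']-[p=p'][l=l']\bigr).
\]
The left-hand side lies in $\mathcal W$, and so do $\gamma[p=p']$ and $\gamma[l=l']$. Hence $(q^2-q)\gamma[p=p'][l=l']$ lies in $\mathcal W$. The lemma follows, because
\[
[p=p'][l=l']=\gamma\,[p=p'][l=l']+[p=p'][l=l'][p\in l].\qedhere
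\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemUncross}]
A graph with vertices of only one kind is a string graph, so assume that $\Gamma$ has both kinds. Take a rectangular array of squares, with a row for each point vertex $i$ and a column for each line vertex $j$. Attach a variable point to every vertical side in the array and a variable line to every horizontal side.

Given a function $w_{ij}(p,p',l,l')$ for each square, let $Z(w)$ be the sum of $\prod_{i,j}w_{ij}$ over all values of the variables. This expression is linear in each $w_{ij}$. If every $w_{ij}$ is the weight of a tile, these tiles fit together into a drawing, and $Z(w)=N_{\Gamma'}(q)$ for its graph $\Gamma'$.

Now take
\[
w_{ij}=\begin{cases}[p=p'][l=l'][p\in l]&\text{if $i$ and $j$ are adjacent in $\Gamma$},\\
(q^2-q)[p=p'][l=l']&\text{otherwise}.\end{cases}
\]
These weights force the point to be constant along each row and the line to be constant along each column. So $Z(w)=(q^2-q)^sN_\Gamma(q)$, where $s$ is the number of nonadjacent pairs $(i,j)$. By Lemma~\ref{lemRing}, every $w_{ij}$ lies in $\mathcal W$. Expanding $Z(w)$ by multilinearity completes the proof.
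\end{proof}

\section{Nested Hilbert schemes and other varieties}\label{secLast}

\subsection{Chains of subschemes of the plane}

For $\mathbf d=(d_1\geqslant\cdots\geqslant d_k)$, the \emph{nested Hilbert scheme} $\Hilb^{\mathbf d}(\A^2)$ parametrizes chains of ideals $I_1\subseteq\cdots\subseteq I_k$ of colengths $d_1,\ldots,d_k$. Cheah~\cite{Cheah} constructed cell decompositions for $\mathbf d=(d+1,d)$. Long chains behave like subschemes of $3$-space.

\begin{cor}
For every non-Tate $\rho$ coming from geometry there is $\mathbf d$ such that twists of $\rho$ occur in both odd and even degrees of $H_c^*(\Hilb^{\mathbf d}(\A^2))$. The same holds for the subvariety of chains supported at the origin. For this $\mathbf d$, neither variety has an affine paving.
\end{cor}

\begin{proof}
Sending a chain to the ideal $\sum_j z^{j-1}I_j+(z^k)$ identifies $\Hilb^{\mathbf d}(\A^2)$ with an open and closed part of the subscheme of $\Hilb^{d_1+\cdots+d_k}(\A^3)$ fixed by the scaling of $z$. The torus $T'$ of Section~\ref{secHoney} contains this scaling, and the dimensions prescribed there determine $\mathbf d$. So $M_\Gamma$ is open and closed in the $T'$-fixed set of one nested Hilbert scheme, and it consists of chains supported at the origin. The $T$-fixed points are again finitely many rational points. The proof of Theorem~\ref{thmUniversal} now applies without change.
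\end{proof}

\subsection{Arbitrary smooth varieties}

For a smooth surface $Z$, the cohomology of $\Hilb^d(Z)$ is a direct sum of twists of the cohomology of products of symmetric powers of $Z$~\cite{GS}. No formula of this kind holds for any smooth variety of higher dimension over $\Qo$, even one without a torus action. Indeed, such a formula would leave only finitely many ramified primes for all $d$ together.

\begin{thm}
Let $Z$ be a smooth, geometrically connected, quasi-projective variety over $\Qo$ of dimension $n\geqslant3$. For every prime $p\neq\ell$ there is $d$ such that some factor of $H^*_c(\Hilb^d(Z))$ is ramified at $p$.
\end{thm}

\begin{proof}
Call a representation \emph{good} if all its factors are unramified at $p$, and call a variety good if its cohomology $H_c^*$ is good. Good representations are closed under subquotients, extensions, tensor products and twists. If two of a variety, a closed subvariety and its complement are good, so is the third.

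If $Z$ is not good, take $d=1$. Otherwise all the ordered configuration spaces $\Conf_k(Z)$ are good, by induction on $k$ and the stratification of $Z^k$ by diagonals. Write $F_j=\Hilb_0^j(\A^n)$. Theorem~\ref{thmUniversal}, applied to the character of $\Qo(\sqrt p)$, shows that some $F_d$ is not good. Take the least such $d$.

Stratify $\Hilb^d(Z)$ by the partition $\lambda=(\lambda_1,\ldots,\lambda_k)$ of $d$ which records the lengths at the points of the support. Ordering these points gives a finite covering $E_\lambda$ of the stratum, and the cohomology of the stratum embeds in that of $E_\lambda$. Local coordinates on $Z$ show that $E_\lambda\to\Conf_k(Z)$ is a Zariski locally trivial bundle with fibre $F_\lambda=\prod_i F_{\lambda_i}$. Its higher direct images are lisse, and over a dense open set they are pulled back from $\Spec\Qo$. As the base is smooth and connected, they are such pullbacks everywhere. So there is a Galois-equivariant spectral sequence
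\[
E_2^{a,b}=H^a_c(\Conf_k(Z))\otimes H_c^b(F_\lambda)\ \Rightarrow\ H_c^{a+b}(E_\lambda).
\]
By the minimality of $d$, all strata with $k\geqslant2$ are good.

The remaining stratum is $E_{(d)}$. Let $b$ be the largest degree for which $H_c^b(F_d)$ is not good. The term $E_2^{2n,b}=H_c^b(F_d)(-n)$ emits no differentials, and it receives differentials only from higher rows, which are good. So a ramified factor survives, and $E_{(d)}$ is not good. Hence $\Hilb^d(Z)$ is not good.
\end{proof}

\begin{rem}
Two questions are left open. First, our construction gives very large values of $d$, and we do not know the least $d$ for which $\Hilb^d_0(\A^3)$ has odd cohomology. Second, we do not decide whether $\#\Hilb^d(\A^3)(\Fq)$ is a polynomial in $q$. The non-Tate factors found here occur in degrees of both parities, and our argument does not exclude their cancellation in the alternating sum.
\end{rem}

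\end{document}
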